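\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\tL}{\mathscr L}
\newcommand{\tZ}{\mathscr Z}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\DHm}{\mathrm{DH}}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\Var}{\mathrm{Var}}
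\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Relative K-polystability versus extremal metrics]{Relative K-polystability versus extremal K\"ahler metrics on Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth Fano varieties which are relatively K-polystable for the anticanonical polarization, but whose first Chern class contains no extremal K\"ahler metric. The Yau--Tian--Donaldson conjecture, which holds for K\"ahler--Einstein metrics, K\"ahler--Ricci solitons and Mabuchi solitons, is therefore false for Calabi's extremal metrics on Fano manifolds. The examples are $\PP^1$-bundles whose stability is governed by a single polynomial with two irrational double roots.
\end{abstract}

\maketitle

\section{Introduction}

Calabi \cite{Cal} proposed the \emph{extremal} K\"ahler metrics as canonical representatives of a K\"ahler class. In the form given to it by Sz\'ekelyhidi \cite{Sz07}, the Yau--Tian--Donaldson (YTD) conjecture predicts that a polarized manifold carries such a metric if and only if it is K-polystable relative to a maximal torus of automorphisms. The necessity of this condition is due to Stoppa--Sz\'ekelyhidi \cite{SS}.

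For a smooth Fano variety $X$ of dimension $n$ and the class $2\pi c_1(X)$, there is much evidence for its sufficiency. When the Futaki invariant vanishes, the conjecture is the theorem of Chen--Donaldson--Sun and Tian \cite{CDS,Tian} on K\"ahler--Einstein metrics. Its analogue holds for K\"ahler--Ricci solitons \cite{DSz} and, more generally, for $v$-solitons with any positive weight $v$ \cite{HL,BLXZ}. Apostolov--Lahdili--Nitta \cite{ALN} brought extremal metrics into this theory. They proved that if the extremal affine-linear function satisfies
\begin{equation}\label{mabuchi}
\ell_{\ext}<2(n+1)
\end{equation}
on the canonical polytope, then $X$ has an extremal metric in $2\pi c_1(X)$ exactly when it has a Mabuchi soliton. Together with \cite{BLXZ}, this proves the conjecture for all Fano manifolds satisfying \eqref{mabuchi}. Without \eqref{mabuchi} the question remained open. The toric Fano manifolds without extremal metrics found by Hwang--Sato--Yotsutani \cite{HSY} are relatively K-unstable, and so agree with the conjecture.

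For general polarizations, Boucksom--Jonsson \cite{BJ} and Trusiani \cite{Tru} have shown that existence is equivalent to \emph{uniform} relative K-stability. On the other hand, Liu \cite{Liu} found a K-polystable polarized fivefold with no extremal metric. His proof develops a mechanism discovered by Apostolov--Calderbank--Gauduchon--T\o nnesen-Friedman \cite{ACGT}: on a $\PP^1$-bundle, the extremal polynomial can have an irrational double root. These manifolds are ruled over products of curves of high genus. The mechanism uses the negative curvature of the base, and by Hwang's theorem \cite{Hw} it cannot occur over a product of K\"ahler--Einstein Fano manifolds with the usual Calabi ansatz.

\bigskip
In this paper we settle the Fano case in the negative.

\begin{thm}\label{main}
There exist smooth Fano varieties $X$, of arbitrarily large dimension and with $\Aut_0(X)=\C^*$, such that
\begin{enumerate}
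\item[(i)] $(X,K_X^{-1})$ is relatively K-polystable;
\item[(ii)] $2\pi c_1(X)$ contains no extremal K\"ahler metric.
\end{enumerate}
\end{thm}

In particular, the equivalence between polystability and reduced uniform stability of Fano varieties \cite{LXZ,BLXZ} does not extend to relative K-stability, even in the smooth case.

\bigskip
Our manifolds are $\PP^1$-bundles over a base $B$ to which the Calabi ansatz does not apply. The proof has two parts.

The first is a criterion, Theorem~\ref{criterion}. We take for $B$ a double cover with a very positive branch divisor. We then show that, under explicit bounds, stability is decided by one polynomial $F$, computed from the Duistermaat--Heckman density of the circle action. The use of branched covers to gain stability is due to Dervan and Dervan--Papazachariou \cite{Der,DP}. We combine it with the concave transform of Boucksom--Chen and Witt Nystr\"om \cite{BC,WN} and with Donaldson's toric functional \cite{Don}. The comparison of a filtration with a toric one follows ideas of \cite{Sz15,CS}. To pass from Galois-invariant test configurations to arbitrary ones, we rely on two results from the recent preprints \cite{BJ,Tru}, stated below as Theorems~\ref{thm:BJ} and~\ref{thm:Tru}.

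The second part is arithmetic. We need $F$ to have irrational double roots \emph{exactly}, although there are only finitely many families of Fano manifolds in each dimension and the polarization cannot be moved. We solve this by showing that, up to a fixed factor, every rational polynomial in a certain open set is the volume polynomial of a suitable base (Lemma~\ref{realize}). The construction gives no explicit value for the dimension.

\section{Preliminaries}

\subsection{Fano manifolds: notation and normalization}\label{s:notation}
Throughout, $X$ is a smooth Fano variety of dimension $n$ with $\Aut_0(X)=\T_\C$, where $\T$ is a circle. The canonically normalized momentum map $\mu_\omega$ will have image $[-1,1]$, with coordinate $z$. The Duistermaat--Heckman probability measure will be $p(z)\,dz$, with $p$ a polynomial which is positive on $[-1,1]$. Unlabelled integrals in $z$ are over $[-1,1]$.

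\begin{defn}
A bounded measurable function $v$ on $[-1,1]$, of any sign, is \emph{balanced} if $\int vp\,dz=1$ and $\int zvp\,dz=0$.
\end{defn}

If $\bar z$ and $\Var$ are the mean and the variance of $p\,dz$, the unique balanced affine function is
\begin{equation}\label{ell}
\ell(z)=1-\bar z\,(z-\bar z)/\Var .
\end{equation}
By Mabuchi's observation \cite[\S4.1]{ALN}, $\ell_{\ext}=2(n+1-\ell)$. Thus a $\T$-invariant $\omega\in2\pi c_1(X)$ is extremal iff it solves
\begin{equation}\label{eq:v}
\Scal(\omega)=2\big(n+1-v(\mu_\omega)\big)
\end{equation}
with $v=\ell$. To a balanced $v$ we associate
\begin{equation}\label{F}
F_v(t):=\int_t^1\big(t+v(z)(z-t)\big)p(z)\,dz .
\end{equation}
Direct computation gives
\begin{equation}\label{F-ode}
\begin{gathered}
F_v'(t)=\int_t^1(1-v)p\,dz-tp(t),\qquad F_v''=(v-1)p-(zp)',\\
F_v(\pm1)=0,\qquad F_v'(\pm1)=\mp p(\pm1).
\end{gathered}
\end{equation}
Hence, for any $g\in C^2[-1,1]$,
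\begin{equation}\label{ibp}
\int F_v\,g''\,dz=\int(zg'-g+vg)\,p\,dz .
\end{equation}
If $K\in C_c^\infty(-1,1)$, then $v+K''/p$ is balanced and $F_{v+K''/p}=F_v+K$.

\subsection{Weighted K-stability}
We use the non-Archimedean formalism of \cite{BHJ,BJ22,BJ}. Test configurations are normal, and are polarized by relatively ample $\Q$-line bundles. For a polarized manifold $(Z,\Lambda)$ of dimension $n$, they define a dense subset $\cH$ of a complete metric space $(\cE^1,d_1)$. The functionals ${\bf E},{\bf I},{\bf J}$ are continuous on $\cE^1$. The entropy is ${\bf H}(\varphi)=\int A_Z\,\MA(\varphi)$, where $A_Z$ is the log discrepancy.

Suppose $\varphi\in\cH$ is represented by $(\tZ,\tL)$, compactified over $\PP^1$ and pulled back so as to dominate $Z\times\PP^1$. With $V=\Lambda^n$ we have
\begin{equation}\label{intersections}
V{\bf E}=\frac{\tL^{n+1}}{n+1},\quad V({\bf I}-{\bf J})=\Lambda\cdot\tL^n-nV{\bf E},\quad V{\bf H}=\big(K^{\log}_{\tZ/\PP^1}-K_Z\big)\cdot\tL^n .
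\end{equation}

Suppose $\T$ acts on $(Z,\Lambda)$, with Duistermaat--Heckman probability measure $p\,dz$. A $\T$-equivariant $\varphi\in\cH$ has a probability measure $\DHm_\varphi$ on $\R^2\ni(z,w)$. It is the limit distribution of the pairs ($\T$-weight, jump of the filtration) on $H^0(k\Lambda)$, divided by $k$. We define ${\bf E}_h$, the bounded function $g_\varphi$, and the reduced norm by
\[
{\bf E}_h(\varphi):=\int h(z)\,w\,\DHm_\varphi=-\int h\,g_\varphi\,p\,dz,\qquad
\|\varphi\|:=\inf_{a\ \rm affine}\int|w-a(z)|\,\DHm_\varphi .
\]
Thus $\|\varphi\|$ is the $d_1$-distance to the real product test configurations coming from $\T$. The norm, and ${\bf E}_h$ for smooth $h$, extend continuously to the $\T$-invariant part of $\cE^1$.

On $(X,K_X^{-1})$, the non-Archimedean Mabuchi energy of the equation \eqref{eq:v} is
\[
{\bf M}_v:={\bf H}-({\bf I}-{\bf J})+{\bf E}_{1-v}.
\]
The relative Donaldson--Futaki invariant of \cite{Sz07} is, up to a positive factor, $\DF_\T:=\DF+{\bf E}_{1-\ell}$. By \cite{BHJ}, $\DF_\T\ge{\bf M}_\ell$, with equality iff the central fibre is reduced.

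\begin{defn}
$(X,K_X^{-1})$ is \emph{relatively K-polystable} if $\DF_\T\ge0$ for all $\T$-equivariant test configurations, with equality only for product test configurations.
\end{defn}

For balanced $v$, the Futaki invariant of \eqref{eq:v} vanishes \cite[\S4.1]{ALN}. The next statement is therefore Theorem B of \cite{BJ} for the weights $(1,n+1-v)$.

\begin{thm}\cite{BJ}\label{thm:BJ}
Let $v<n+1$ be smooth and balanced. Let $S\subset\Aut(X)$ be a compact group containing $\T$ and commuting with it. Then \eqref{eq:v} has an $S$-invariant solution in $2\pi c_1(X)$ if and only if there is $\epsilon>0$ such that ${\bf M}_v(\varphi)\ge\epsilon\|\varphi\|$ for all $S$-invariant $\varphi\in\cE^1$.
\end{thm}

We also need the equivariant regularization of the entropy.

\begin{thm}\cite[Cor.~A]{Tru}\label{thm:Tru}
Let $\T$ act on a polarized manifold $(Z,\Lambda)$. Every $\T$-invariant $\varphi\in\cE^1$ is the limit of $\T$-equivariant test configurations $\varphi_k$ with ${\bf H}(\varphi_k)\to{\bf H}(\varphi)$.
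\end{thm}

\subsection{Two lemmas on convex functions}
On a rational polytope $\Delta$, $dS$ denotes the boundary measure normalized by the lattice, as in \cite{Don}. We write $\EE$ for the mean over $\Delta$ and $\partial_\eta f$ for the derivative of $f$ along a vector $\eta$.

\begin{lemma}\label{EM}
Let $G$ be continuous and concave on a rational polytope $\Delta\subset\R^n$. For sufficiently divisible $k\to\infty$,
\[
\sum_{\alpha\in k\Delta\cap\Z^n}G(\alpha/k)\le k^n\int_\Delta G+\frac{k^{n-1}}2\int_{\partial\Delta}G\,dS+o(k^{n-1}).
\]
\end{lemma}
\begin{proof}
Put $e_k(u)=k^{1-n}\big(\sum_\alpha u(\alpha/k)-k^n\int_\Delta u\big)$. For polynomials $u$, the Euler--Maclaurin formula gives $e_k(u)\to\frac12\int_{\partial\Delta}u\,dS$.

For each unit lattice cube in $k\Delta$, take the mean of $u(\cdot/k)$ over its vertices minus the mean over the cube. Let $i_k(u)$ be $k^{1-n}$ times the sum of these differences. Then $i_k(u)\to0$ for polynomials, and $i_k(G)\le0$ by concavity. The signed measures $e_k-i_k$ live within $O(1/k)$ of $\partial\Delta$ and have bounded total variation. By density of polynomials, $(e_k-i_k)(G)\to\frac12\int_{\partial\Delta}G\,dS$.
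\end{proof}

\begin{lemma}\label{MAD}
Let $f$ be smooth and strictly convex near a polytope $\Delta$, and put $Q(y)=\max_{y'\in\Delta}\partial_{y'-y}f(y)\ge0$. Then $\EE|f-\EE f|\le2\,\EE Q$.
\end{lemma}
\begin{proof}
Let $q=\dim\Delta$ and normalize $\vol(\Delta)=1$. Put $\Delta^t=\Delta\cap\{f\le t\}$ and $\theta(t)=\vol(\Delta^t)$. Let $h_\Delta$ be the support function and $\nu$ the unit outer normal of $\Delta^t$. The function $h_\Delta(\nu)-y\cdot\nu$ vanishes on $\partial\Delta$. So the coarea formula and Minkowski's first inequality for mixed volumes \cite{Sch} give
\[
\EE Q=\int dt\int_{\partial\Delta^t}\big(h_\Delta(\nu)-y\cdot\nu\big)\ge\int q\,(\theta^{1-1/q}-\theta)\,dt\ge\int\theta(1-\theta)\,dt .
\]
The last integral is half the mean of $|f(y)-f(y')|$ over $\Delta\times\Delta$, hence at least $\frac12\EE|f-\EE f|$.
\end{proof}

\section{A class of Fano manifolds with a circle action}

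\subsection{Blocks}
A \emph{block} is a projective manifold $W$ with two line bundles $L,\gamma$, written additively, of one of the three types below. In each case $L+z\gamma$ is ample for $z\in[-1,1]$. The \emph{volume polynomial} of the block is $(L+z\gamma)^{\dim W}$, considered up to a constant factor.

\smallskip\noindent\textbf{Type I.} Here $W=\PP^d$, $L=xH$ and $\gamma=\pm H$, with integers $x\ge2$ and $d\ge16(x+1)$. The volume polynomial is $(x\pm z)^d$.

\smallskip\noindent\textbf{Type II.} Here $W$ is the toric manifold $\PP(\cO^{\oplus a}\oplus\cO(1)^{\oplus b})\to\PP^{c-1}$. Its homogeneous coordinates form three groups, of sizes $c,a,b$ and degrees $H$, $H'$, $H'-H$, where $H'$ is the tautological class. We take $L=xH+mH'$ and $\gamma=H$, with integers $x\ge2$, $m\ge1$ and
\[
\min(a,b,c-b)\ge16(x+m+1).
\]
The volume polynomial is
\begin{equation}\label{typeII}
\int_0^m(x+z+r)^{c-1}(m-r)^{a-1}r^{b-1}\,dr .
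\end{equation}

\smallskip\noindent\textbf{Type III.} This is a complete intersection in a product of projective spaces. Let $1\le a\le12$ and $1\le i\le4$. The equations are indexed by $e\in\{0\}\cup\{a\}\cup\{(a,i)\}$. The factors are:
\begin{itemize}
\item for each $a$, a $\PP^d$ on which $L+z\gamma$ has degree $2+z$;
\item for each $(a,i)$, a $\PP^{d'}$ on which $L+z\gamma$ has degree $1$;
\item for each $e$, a \emph{private} factor $\PP^{N_e}$ on which $L+z\gamma$ has a constant degree $m_e\ge1$.
\end{itemize}
Each equation $e$ involves its private factor, and in addition the following ones:
\begin{itemize}
\item the equation $0$ involves all the factors $(a,i)$;
\item the equation $a$ involves the factors $a$ and $(a,1),\dots,(a,4)$;
\item the equation $(a,i)$ involves the factor $(a,i)$.
\end{itemize}
The equation $e$ reads $\sum_s s\,u_{e,s}=0$. Here $s$ runs over all multilinear monomials in the non-private factors involved, and the $u_{e,s}$ are distinct coordinates of $\PP^{N_e}$. We assume $N_e$ large enough for this to be possible. Then $W$ is a fibre product of projective bundles over the non-private factors, so it is smooth.

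Write $\PP^{d_j}$ for an arbitrary factor, $c_j(z)$ for the degree of $L+z\gamma$ on it, and $J_e$ for the set of factors involved in $e$. Each factor lies in at most three of the sets $J_e$. We require, for a number $\lambda\ge4$ called the \emph{stiffness} of the block, that
\[
d_j-2\ge(8+2\lambda)\,c_j(z)\qquad\text{for all $j$ and all $z\in[-1,1]$}.
\]
The volume polynomial is
\begin{equation}\label{typeIII}
\prod_e\Big(\sum_{j\in J_e}\frac{\partial}{\partial c_j}\Big)\prod_jc_j^{d_j}\ \Big|_{c_j=c_j(z)} .
\end{equation}

\subsection{The Fano manifolds}\label{s:X}
Let $W=W_0\times\dots\times W_q$ be a product of blocks, of dimension $n-1$. We assume that $W_0$ is of type III with stiffness $\lambda$, that the others are of type I or II, and that some block is of type I with $\gamma=-H$. Let $L$ and $\gamma$ be the sums of the line bundles of the blocks. By the inequalities imposed above,
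\[
\Theta:=-K_W-2L
\]
is ample. Both $L$ and $\Theta$ are globally generated.

Let $B\to W$ be the double cover branched along a smooth $D\in|2(L+\Theta)|$, with involution $\iota$. Omitting pull-backs, $-K_B=L$. We set
\[
X:=\PP_B(\cO\oplus\gamma),\qquad\text{so that}\qquad H^0(X,-kK_X)=\bigoplus_{|j|\le k}H^0(B,kL+j\gamma).
\]
As $L\pm\gamma$ are ample, $X$ is a smooth Fano variety. The circle $\T$ acts on the fibres, with weight $j$ on the $j$-th summand. Its canonical polytope is $[-1,1]$, and $p$ is proportional to the product of the volume polynomials of the blocks.

\begin{lemma}
$\Aut_0(X)=\T_\C$.
\end{lemma}
\begin{proof}
The direct image of $T_B$ on $W$ is $T_W(-\log D)\oplus T_W(-L-\Theta)$. Since $K_W+D=\Theta$, the first summand is $\Omega_W^{n-2}(\log D)\otimes\cO(-\Theta)$. It has no sections, by the logarithmic Akizuki--Nakano theorem \cite{EV}. The second has no sections by Wahl's theorem \cite{Wahl}, as $W$ is not a projective space.

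Every vector field on $X$ descends to $B$, so it is vertical, that is, a section of $\cO\oplus\gamma\oplus\gamma^{-1}$ on $B$. Each of $\pm\gamma$ has negative degree on a covering family of curves, so only the first summand has sections.
\end{proof}

The quotient of $X$ by $\{1,\iota\}\times\{\pm1\}$, where $\pm1\in\T$, is the manifold
\[
Z:=\PP_W(\cO\oplus2\gamma).
\]
The map $\pi:X\to Z$ is branched, with order two, along the simple normal crossing divisor $D_Z$ formed by the preimage of $D$ and the two distinguished sections. Put $\Lambda=-(K_Z+\frac12D_Z)$. Then $\pi^*\Lambda=-K_X$, and for even $k$,
\begin{equation}\label{Z}
K_Z=-\Theta-2\Lambda,\qquad H^0(Z,k\Lambda)=\bigoplus_{|j|\le k,\ j\ \rm even}H^0(W,kL+j\gamma).
\end{equation}

\subsection{The polytopes}\label{s:polytopes}
We call the homogeneous coordinates of all the blocks \emph{variables}, and identify a monomial with its exponent in $\Z^{\rm var}$. In each equation $e$ of $W_0$ we choose two monomials $\mu_e,\mu_e'$, in such a way that all the chosen monomials have pairwise disjoint supports. In each factor at least two variables remain unused. Let
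\[
\Gamma:=\Z^{\rm var}/\langle\mu_e-\mu_e'\rangle_e ,
\]
and let $\mathcal C\subset\Gamma_\R$ be the image of $\R_{\ge0}^{\rm var}$. The degree is well defined on $\Gamma_\R$. For a class $c$ we put $\Delta(c)=\mathcal C\cap\deg^{-1}(c)$, with the measures normalized by the lattice $\Gamma\cap\ker\deg$.

Each point of $\mathcal C$ has a unique \emph{standard} representative in $\R^{\rm var}_{\ge0}$, namely one which vanishes, for every $e$, at some variable of $\mu_e$. It is integral for points of $\Gamma$.

\begin{lemma}\label{valuation}
There is a $\Gamma$-valued valuation such that, for each class $c=kL+j\gamma+k'\Theta$ with $|j|\le k$ and $k'\ge0$, it takes exactly $h^0(W,c)$ values on $H^0(W,c)\setminus\{0\}$, namely the lattice points of $\Delta(c)$.
\end{lemma}
\begin{proof}
By K\"unneth's formula we may treat one block at a time, and the toric blocks are clear. For $W_0$, all line bundles in the Koszul complex twisted by $c$ have degrees $\ge-3$ on each factor, so they have no higher cohomology. Hence $H^0(W_0,c)$ is the degree $c$ part of the polynomial ring modulo the equations.

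Solve the equation $e$ for the private variable occurring in $\mu_e$. This maps the ring to the field of rational functions in the remaining variables, whose exponent lattice is identified with $\Gamma$. Take the lowest-term valuation for a lexicographic order in which the private variables $u_{e,s}$ not occurring in $\mu_e,\mu_e'$ come first. Then $\mu_e'$ is the lowest term of the equation $e$ after $\mu_e$ is removed, so the value of each monomial is its class in $\Gamma$.

The monomials divisible by no $\mu_e$ span the ring, because substituting for $\mu_e$ lowers the degree in the variables we solved for. They are the standard representatives of the points of $\mathcal C\cap\Gamma$, so their values are distinct.
\end{proof}

The cone $\mathcal C$ is defined by inequalities $l\ge0$ of two kinds. Either $l=y_i$ for a variable $i$ in none of the chosen monomials, or $l=y_i+y_{i'}$ with $i$ in $\mu_e$ and $i'$ in $\mu_e'$. Using the unused variables, we see that each $l$ is primitive on $\Gamma\cap\ker\deg$ and vanishes somewhere on $\Delta(\Theta)$. The vector
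\[
\kappa:=(1,\dots,1)-\tfrac12\sum_e(\mu_e+\mu_e')
\]
has all entries $\ge\frac12$, has degree $-K_W$, and satisfies $l(\kappa)=1$ for every $l$.

Put $\Delta_z=\Delta(L+z\gamma)$. It is the product of the polytopes $\Delta_{j,z}$ of the blocks, and its volume is proportional to $p(z)$. Up to a null set, $\Delta_z$ is the disjoint union of \emph{cells}, indexed by the maps $\sigma$ with $\sigma(e)\in J_e$. On the cell $\sigma$, the standard representative vanishes at the variable of $\mu_e$ belonging to the factor $\sigma(e)$, for each $e$.

Let $\pi_\sigma(z)$ be the relative volume of the cell. It is obtained by normalizing the functions ${\rm const}_\sigma\cdot(2+z)^{-k_\sigma}$ to have sum $1$, where $0\le k_\sigma\le12$ counts the equations for which $\sigma(e)$ is one of the twelve factors $a$. Therefore
\begin{equation}\label{pi}
|\pi_\sigma'|\le12\,\pi_\sigma,\qquad|\pi''_\sigma|\le200\,\pi_\sigma .
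\end{equation}

On a given cell, divide the variables which are not set to zero into \emph{groups} $I$: one for each projective factor in types I and III, and three for each block of type II. Let $k_I$ be the size of $I$. A point of the cell is written
\[
y=\sum_I\rho_I\,\omega_I ,
\]
with $\omega_I$ in the standard simplex spanned by $I$. For a projective factor, $\rho_I$ is the degree of $L+z\gamma$ on it. For a block of type II, the three radii are $x+z+r$, $m-r$ and $r$, with $r\in[0,m]$. With $\lambda_0=\lambda$ and $\lambda_j=4$ for $j\ge1$, the definition of the blocks gives
\begin{equation}\label{stiff}
k_I\ge(8+2\lambda_j)\max(\rho_I,1)\qquad\text{for each group $I$ of the block $W_j$.}
\end{equation}

Under the uniform measure on the cell, the $\omega_I$ and the $r$'s are independent. The $\omega_I$ are uniform, and each $r$ has density proportional to the integrand in \eqref{typeII}. Let $r=r(z,\tau)$, $0<\tau<1$, be the quantile function of this density. Then $(\tau,\omega)\mapsto y$ pushes a probability measure \emph{independent of $z$} forward to the uniform measure on the cell. We denote by a dot the derivative in $z$ with $\sigma,\tau,\omega$ fixed.

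\begin{lemma}\label{transport}
We have $|\dot\rho_I|\le1$ and $|\ddot\rho_I|\le C_W\rho_I$, where $C_W\ge1$ depends only on the set of distinct blocks of type II occurring in $W$. Moreover, $\ddot\rho_I=0$ in types I and III. The vector field $\Xi:=y-z\dot y$ on $\Delta_z$ is Lipschitz, has degree $L$, and satisfies $l(\Xi)=0$ on $\{l=0\}$. On the cell $\sigma$,
\begin{equation}\label{div}
\dv\Xi=n-1-z\,\frac{p'}p-z\,\frac{\pi_\sigma'}{\pi_\sigma}.
\end{equation}
\end{lemma}
\begin{proof}
For the bounds, only type II needs an argument. The logarithmic $z$-derivative of the density of $r$ decreases with $r$, so $r$ decreases stochastically with $z$ and $\dot r\le0$. For the variable $s=x+z+r$, the logarithmic $z$-derivative of the density is, up to a constant,
\[
\frac{a-1}{m+x+z-s}-\frac{b-1}{s-x-z}.
\]
This increases with $s$, so $\dot r\ge-1$.

Let $P(z,r)$ be the distribution function of $r$. As polynomials in $r$, $P$ is divisible by $r^b$ and $1-P$ by $(m-r)^a$. Hence $\dot r=-\partial_zP/\partial_rP$ is $r(m-r)$ times a smooth function on $[-1,1]\times[0,m]$. The same then holds for $\ddot r$, which gives $C_W$.

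On the standard representative, $\dot y$ multiplies the coordinates in $I$ by the smooth function $\dot\rho_I/\rho_I$. This gives the regularity of $\Xi$ and its tangency to the facets. The flow of $\dot y$ preserves the uniform probability measures on the cells, so $\dv\dot y=(\log p\pi_\sigma)'$. This gives \eqref{div}.
\end{proof}

\subsection{Volume polynomials}
The blocks of type III give exact control of a factor of $p$.

\begin{lemma}\label{realize}
Given $\lambda\ge4$ and $x_*\ge1$, there is an integer $d$ with the following property. For every $R\in\Q[z]$ of degree $12$ with distinct roots in $(-2-x_*,-2)$, there are blocks of type III, of stiffness $\lambda$ and arbitrarily large dimension, with volume polynomial $(2+z)^{12(d-1)}R(z)$.
\end{lemma}
\begin{proof}
Fix integers $d'\ge10+2\lambda$ and $d\ge5x_*d'$. In \eqref{typeIII}, the derivative along the private factor $e$ acts as multiplication by $\alpha_e:=N_e/m_e$. Any rational numbers $\alpha_e\ge d'$ come from blocks of stiffness $\lambda$ and arbitrarily large dimension, since we can multiply $N_e$ and $m_e$ by a large integer. It remains to choose the $\alpha_e$.

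Put $x=2+z$ and $u_{a,i}=\alpha_{a,i}/(\alpha_{a,i}+d')$. Apply first the operators of the equations $(a,i)$. Along the direction in which the degrees on the factors $(a,1),\dots,(a,4)$ all increase at unit speed, the result has first and second logarithmic derivatives $\beta_a$ and $-C_a$, where
\[
\beta_a=4(d'-1)+\sum_iu_{a,i},\qquad C_a=4(d'-1)+\sum_iu_{a,i}^2 .
\]
The operator of the equation $a$ now multiplies by $B_a=\alpha_a+\beta_a+d/x$, and changes the first logarithmic derivative to $\beta_a-C_a/B_a$. The operator of the equation $0$ then multiplies by $\alpha-\sum_aC_a/B_a$, where $\alpha=\alpha_0+\sum_a\beta_a$. With $\varepsilon_a=d/(\alpha_a+\beta_a)$, the volume polynomial is therefore
\begin{equation}\label{star}
x^{12(d-1)}\prod_a\Big(1+\frac x{\varepsilon_a}\Big)\cdot\Big(1-\sum_a\frac{c_a\,x}{x+\varepsilon_a}\Big),\qquad c_a=\frac{C_a\varepsilon_a}{\alpha d}.
\end{equation}

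View $R$ as a polynomial in $x$ with $R(0)=1$ and roots $-r_a$, where $0<r_a<x_*$. Comparing values at $0$ and at the distinct points $-\varepsilon_a$, we see that \eqref{star} equals $x^{12(d-1)}R$ provided
\[
c_a=c_a(\varepsilon):=R(-\varepsilon_a)\Big/\prod_{a'\ne a}(1-\varepsilon_a/\varepsilon_{a'}).
\]
The map $\varepsilon\mapsto(d\,c_a(\varepsilon)/\varepsilon_a)_a$ vanishes at $\varepsilon=(r_a)$, and its Jacobian there is diagonal and invertible. So, for a large integer $\alpha$, there is a rational $\varepsilon$ near $(r_a)$ such that all the rational numbers
\[
\alpha d\,c_a(\varepsilon)/\varepsilon_a-4(d'-1)
\]
lie in $(1,2)$. By Lagrange's four-square theorem and the density of rational points on a sphere with a rational point, each of them equals $\sum_iu_{a,i}^2$ with rational $u_{a,i}\in(\frac12,1)$. These choices determine rational numbers
\[
\alpha_{a,i}=\frac{d'u_{a,i}}{1-u_{a,i}},\qquad\alpha_a=\frac d{\varepsilon_a}-\beta_a,\qquad\alpha_0=\alpha-\sum_a\beta_a .
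\]
As $\beta_a<4d'$ and $\varepsilon_a<x_*$, they are all at least $d'$.
\end{proof}

The other blocks give approximate control of $\log p$.

\begin{lemma}\label{dense}
Let $\psi\in C^\infty[-1,1]$ satisfy $\psi''<0$ and $\psi'''<0$. Up to additive constants, $\psi$ is a $C^\infty$-limit of finite sums $\sum_k\alpha_k\log p_k$, where $\alpha_k>0$ and the $p_k$ are volume polynomials of blocks of type I or II.
\end{lemma}
\begin{proof}
These limits form a closed convex cone. It contains $\pm z=\lim_{x\to\infty}x\log(1\pm z/x)$.

Fix rational numbers $z_0$ and $\beta>0$, and a large integer $x$. Take $m=x^2$ and $(c,b,a)=N\big(x^2,\beta,x^2(x-z_0)\big)$. For large and divisible $N$ this defines a block of type II. By Laplace's method, $N^{-1}$ times the logarithm of \eqref{typeII} converges in $C^\infty$, as $N\to\infty$, to
\[
\max_{0<r<m}\Big(x^2\log(x+z+r)+\beta\log r+x^2(x-z_0)\log(x^2-r)\Big).
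\]
The maximum is attained at a unique nondegenerate critical point $r(z)$, and its derivative in $z$ is $x^2/(x+z+r(z))$.

As $x\to\infty$, the critical point equation tends to $z_0-z-r+\beta/r=0$. By the implicit function theorem, the derivative minus $x$ tends in $C^\infty$ to
\[
-z_0-\theta_\beta(z-z_0),\qquad\theta_\beta(s):=\tfrac12\big(s+\sqrt{s^2+4\beta}\big).
\]
Hence the cone contains the primitives of $-\theta_\beta(z-z_0)$ for all real $z_0$.

Extend $-\psi'''$ to a function $\chi\ge0$ in $C_c^\infty(\R)$ with $\int_{-\infty}^{-1}\chi=-\psi''(-1)$. Then $\psi'={\rm const}-s_+*\chi$, where $s_+=\max(s,0)$. Taking Riemann sums, the cone contains the primitives of $-\theta_\beta*\chi$. As $\beta\to0$ we have $\theta_\beta\to s_+$ uniformly, so $\theta_\beta*\chi\to s_+*\chi$ in $C^\infty$.
\end{proof}

\section{Proof of main results}

\subsection{The main inequality}
Let $W,X,Z$ be as in \S\ref{s:X}.

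\begin{defn}
A balanced function $v$ is \emph{tame} if, on $[-1,1]$,
\[
0\le F_v<p/C_W\qquad\text{and}\qquad100\,|F_v'|/p+1000<\lambda .
\]
\end{defn}

On $(Z,\Lambda)$ we consider the functional
\[
{\bf N}_v:=\tfrac12{\bf H}-({\bf I}-{\bf J})+{\bf E}_{1-v}.
\]

\begin{prop}\label{key}
If $v$ is tame, every $\T$-equivariant test configuration $\varphi$ of $(Z,\Lambda)$ satisfies
\[
{\bf N}_v(\varphi)\ge\frac12\int|w+g_\varphi(z)|\,\DHm_\varphi .
\]
\end{prop}
\begin{proof}
Both sides are homogeneous under base change and invariant under adding constants to $\varphi$. We may therefore assume that the central fibre is reduced, so that $K^{\log}_{\tZ/\PP^1}=K_{\tZ/\PP^1}$, and that $\tL-\Lambda$ is effective on a dominating model. By \eqref{intersections} and \eqref{Z},
\begin{equation}\label{N}
{\bf N}_v=\frac1{2V}\big(K_{\tZ/\PP^1}+\Theta\big)\cdot\tL^n+n{\bf E}+{\bf E}_{1-v}.
\end{equation}

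\smallskip\noindent\emph{Step 1: reduction to a convex function.}
By \eqref{Z} and Lemma~\ref{valuation}, the $\T$-weight and the valuation label the sections of $k\Lambda$ by the lattice points of $k\Delta$, where
\[
\Delta=\{(z,y):\ z\in[-1,1],\ y\in\Delta_z\}.
\]
Since $j$ is even in \eqref{Z}, the lattice measure of $\Delta$ is $\frac12\,dz\,dy$. Its boundary measure is $\frac12\,dz\,dS$ on the sides and $dy$ on the facets $z=\pm1$.

For a lattice point $\alpha$, let ${\rm wt}_k(\alpha)$ be the largest jump of a $\T$-eigensection with label $\alpha$. These numbers are nonnegative and superadditive, and their sum is the total weight
\[
\frac{\tL^{n+1}}{(n+1)!}\,k^{n+1}-\frac{K_{\tZ/\PP^1}\cdot\tL^n}{2\,n!}\,k^n+O(k^{n-1}),
\]
see \cite{BHJ}. Let $G\ge0$ be the concave transform, extended upper semicontinuously to $\partial\Delta$. It is continuous because $\Delta$ is a polytope \cite{GKR}, and ${\rm wt}_k(\alpha)\le kG(\alpha/k)$. By \cite{BC,WN}, $\int_\Delta G=\tL^{n+1}/(n+1)!$, and $\DHm_\varphi$ is the image of the uniform measure under $(z,G)$. Put $f=-G$. Then $g:=g_\varphi$ is the mean of $f$ over $\Delta_z$. Lemma~\ref{EM} yields
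\begin{equation}\label{K}
\frac1{n!}\,K_{\tZ/\PP^1}\cdot\tL^n\ge\int_{\partial\Delta}f\,dS .
\end{equation}

Let $\hat\Delta=\{(z,y,w):0\le w\le G(z,y)\}$. For rational $s>0$, consider the semiample test configuration $\tL+s\Theta$ of $\Lambda+s\Theta$. Multiplying sections by sections of multiples of $\Theta$, we see that its concave transform is at least $G(z,y)$ at $(z,y+sy')$, for all $y'\in\Delta(\Theta)$. It is also nonnegative. Hence
\[
\frac{(\tL+s\Theta)^{n+1}}{(n+1)!}\ge\vol\big(\hat\Delta+s\Delta(\Theta)\big),
\]
with equality at $s=0$. Therefore
\begin{equation}\label{Theta}
\frac1{n!}\,\Theta\cdot\tL^n\ge\frac d{ds}\Big|_{s=0}\vol\big(\hat\Delta+s\Delta(\Theta)\big).
\end{equation}

Substituting \eqref{K} and \eqref{Theta} in \eqref{N} bounds ${\bf N}_v$ from below by an expression in $G$. We shall prove that this expression is at least $\frac12\EE|f-g|$. Both quantities are continuous under uniform convergence of nonnegative concave functions. So we may assume that $f$ is smooth and strictly convex near $\Delta$.

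\smallskip\noindent\emph{Step 2: integration by parts on the slices.}
Fix $y_\Theta\in\Delta(\Theta)$. The derivative in \eqref{Theta} is the integral over $\partial\hat\Delta$ of the support function of $\Delta(\Theta)-y_\Theta$. The facets $z=\pm1$ and $w=0$ contribute nothing. Since each $l$ vanishes somewhere on $\Delta(\Theta)$, the derivative equals $\frac12\int{\rm Mix}(z)\,dz$, where
\[
{\rm Mix}(z)=\int_{\Delta_z}\max_{y'\in\Delta(\Theta)}\partial_{y'-y_\Theta}f\,dy-\sum_ll(y_\Theta)\int_{\Delta_z\cap\{l=0\}}f\,dS .
\]
The vector field $2\Xi-\kappa+y_\Theta$ has degree $2L+K_W+\Theta=0$, so it is tangent to the affine span of $\Delta_z$. By Lemma~\ref{transport}, its outward flux through the facet $\{l=0\}$ is $(1-l(y_\Theta))\,dS$. The divergence theorem gives
\[
\int_{\partial\Delta_z}f\,dS+{\rm Mix}(z)=\int_{\Delta_z}\big(Y+2f\dv\Xi\big)\,dy,\qquad Y:=\max_{y'\in\Delta(\Theta)}\partial_{2\Xi-\kappa+y'}f .
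\]
The lower bound for ${\bf N}_v$ thus becomes
\[
p(1)g(1)+p(-1)g(-1)+\EE\big[\tfrac12Y+f\dv\Xi\big]+\int(v-1-n)\,gp\,dz .
\]
Let $g_\sigma(z)$ be the mean of $f$ on the cell $\sigma$, so that $g=\sum_\sigma\pi_\sigma g_\sigma$, and write $F=F_v$. By \eqref{div} and \eqref{ibp}, the last expression equals
\[
\int Fg''\,dz-\int zp\sum_\sigma\pi_\sigma'g_\sigma\,dz+\tfrac12\EE Y .
\]
We have $(\pi_\sigma g_\sigma)''=\pi_\sigma g_\sigma''+2(\pi_\sigma'g_\sigma)'-\pi_\sigma''g_\sigma$ and $F(\pm1)=0$. So it also equals
\begin{equation}\label{three}
\int F\sum_\sigma\pi_\sigma g_\sigma''\,dz-\EE[fh]+\tfrac12\EE Y,\qquad h:=\frac{(2F'+zp)\pi_\sigma'+F\pi_\sigma''}{p\,\pi_\sigma}\ \text{ on the cell }\sigma .
\end{equation}

\smallskip\noindent\emph{Step 3: estimating the three terms.}
Write $y=(y_j)$ according to the blocks, and put
\[
Q_j=\max_{y_j''\in\Delta_{j,z}}\partial_{y_j''-y_j}f\ge0 .
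\]

We begin with $Y$. Let $\bar\omega_I$ be the barycentre of the simplex of $I$, and let $\bar y=\sum_I\rho_I\bar\omega_I$. We have $\Xi=\sum_I\xi_I\omega_I$, with $\xi_I=\rho_I-z\dot\rho_I\le\rho_I+1$. Let $\tilde\Xi$ be obtained from $\Xi$ by replacing $\omega_I$ with $\bar\omega_I$ whenever $\xi_I\ge0$. Let $y_j''$ realize $Q_j$, and put
\[
y':=\kappa-2\tilde\Xi-\sum_j\lambda_j(\bar y_j-y_j'').
\]
This vector has degree $\Theta$. By \eqref{stiff}, the entries of $2\tilde\Xi+\sum_j\lambda_j\bar y_j$ are at most $\frac12$, while those of $\kappa$ are at least $\frac12$. Hence $y'\in\Delta(\Theta)$, and
\[
Y\ge2\,\partial_{\Xi-\tilde\Xi}f+\sum_j\lambda_j\,\partial_{y_j-\bar y_j}f+\sum_j\lambda_jQ_j .
\]
The first two terms are combinations of the functions $\partial_{\omega_I-\bar\omega_I}f$, with nonnegative coefficients that do not depend on $\omega$. By convexity and Jensen's inequality, each of these functions has nonnegative mean over $\omega_I$. Thus
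\[
\tfrac12\EE Y\ge\tfrac\lambda2\,\EE Q_0+2\sum_{j\ge1}\EE Q_j .
\]

Next, differentiate $g_\sigma$ twice using the parametrization of \S\ref{s:polytopes}. As $f$ is convex, $g_\sigma''$ is at least the mean of $\partial_{\ddot y}f$ over the cell. The vector $\ddot y_j$ has degree $0$ and vanishes for $j=0$. By Lemma~\ref{transport}, $y_j-\ddot y_j/C_W\in\Delta_{j,z}$, so $\partial_{\ddot y_j}f\ge-C_WQ_j$. Since $0\le C_WF\le p$, we get
\[
\int F\sum_\sigma\pi_\sigma g_\sigma''\,dz\ge-\sum_{j\ge1}\EE Q_j .
\]

Finally, $h$ depends only on $(z,y_0)$, and has mean zero over $\Delta_{0,z}$ because $\sum_\sigma\pi_\sigma=1$. By \eqref{pi} and tameness,
\[
|h|\le212+24\,|F'|/p\le\tfrac\lambda4-\tfrac12 .
\]
Lemma~\ref{MAD}, applied on $\Delta_{0,z}$ with the other coordinates fixed, gives $|\EE[fh]|\le(\frac\lambda2-1)\,\EE Q_0$.

So \eqref{three} is at least $\EE\sum_{j\ge0}Q_j$. By Lemma~\ref{MAD} applied on the product $\Delta_z$, this is at least $\frac12\EE|f-g|$.
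\end{proof}

\subsection{A criterion for existence and for polystability}

\begin{prop}\label{exist}
Let $v<n+1$ be smooth and tame, with $F_v>0$ on $(-1,1)$. Then \eqref{eq:v} has a $\T$-invariant solution on $X$, and there is $\epsilon>0$ such that ${\bf M}_v\ge\epsilon\|\cdot\|$ for all $\T$-equivariant test configurations of $X$.
\end{prop}
\begin{proof}
Let $h$ be measurable with $|h|\le1$ and $\int hp\,dz=\int zhp\,dz=0$. The function $F_v-F_{v-h}$ vanishes with its derivative at $\pm1$, and has second derivative $hp$. By \eqref{F-ode}, $F_v\ge c(1-z^2)$ for some $c>0$. Hence $v-\epsilon h$ is tame for some $\epsilon\in(0,\frac12)$ independent of $h$. For a $\T$-equivariant test configuration $\varphi$ of $Z$, Proposition~\ref{key} gives
\[
{\bf N}_v(\varphi)={\bf N}_{v-\epsilon h}(\varphi)+\epsilon\int hg_\varphi p\,dz\ge\frac12\int|w+g_\varphi|\,\DHm_\varphi+\epsilon\int hg_\varphi p\,dz .
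\]
By duality, the supremum of the last integral over $h$ is $\inf_a\int|g_\varphi-a|\,p\,dz$, with $a$ affine. So ${\bf N}_v(\varphi)\ge\epsilon\|\varphi\|$. By Theorem~\ref{thm:Tru}, this inequality extends to all $\T$-invariant elements of $\cE^1(Z)$.

Let $S=\T\times\{1,\iota\}$, and let $\tilde\varphi\in\cE^1(X)$ be $S$-invariant. It is a decreasing limit of $\T$-equivariant test configurations. Taking the maximum with their images under $\iota$, we may assume that these are $S$-equivariant, and hence pulled back from $Z$. The pull-back $\pi^*$ preserves $d_1$, ${\bf I}$, ${\bf J}$ and $\DHm$, and $\pi_*\MA(\pi^*\varphi)=\MA(\varphi)$; compare \cite{DP}. Passing to the limit, $\tilde\varphi=\pi^*\varphi$ for a $\T$-invariant $\varphi\in\cE^1(Z)$ with the same ${\bf I}-{\bf J}$, ${\bf E}_{1-v}$ and norm, and with $\pi_*\MA(\tilde\varphi)=\MA(\varphi)$.

Since $K_X=\pi^*(K_Z+\frac12D_Z)$ and $(Z,D_Z)$ is log canonical, on divisorial valuations we have
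\[
A_X=A_{(Z,D_Z/2)}\circ\pi=\tfrac12\big(A_Z+A_{(Z,D_Z)}\big)\circ\pi\ge\tfrac12A_Z\circ\pi .
\]
This inequality holds everywhere, because $A_X$ is the largest lower semicontinuous extension of its restriction to divisorial valuations. Therefore
\[
{\bf M}_v(\tilde\varphi)\ge{\bf N}_v(\varphi)\ge\epsilon\|\tilde\varphi\| .
\]
Theorem~\ref{thm:BJ} for $S$ gives a solution of \eqref{eq:v}. Applied again with $S=\T$, it gives the last assertion.
\end{proof}

\begin{thm}\label{criterion}
Let $X$ be as in \S\ref{s:X}, and suppose that $\ell$ is tame and $\ell<n+1$. Put $F=F_\ell$. Then:
\begin{enumerate}
\item[(i)] $2\pi c_1(X)$ contains an extremal metric iff $F$ has no zero in $(-1,1)$;
\item[(ii)] $(X,K_X^{-1})$ is relatively K-polystable iff $F$ has no rational zero in $(-1,1)$.
\end{enumerate}
\end{thm}
\begin{proof}
For rational $t\in(-1,1)$, let $\varphi_t$ be the deformation to the normal cone of the section $z=1$, with parameter $1-t$. It is not a product, and its central fibre is reduced. Its filtration has the single jump $-kf_t(j/k)$ on $H^0(B,kL+j\gamma)$, where $f_t=(z-t)_+$. As $-K_B=L$, the Riemann--Roch theorem shows that, up to a constant factor and with $z=j/k$,
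\[
h^0(B,kL+j\gamma)=k^{n-1}p+\tfrac12k^{n-2}\big((n-1)p-zp'\big)+O(k^{n-3}).
\]
Summing over $j$, as in \cite{ACGT}, gives
\[
\DF(\varphi_t)=f_t(1)p(1)+\int f_t\,\big((n-1)p-zp'\big)\,dz-n\int f_t\,p\,dz=\int_t^1zp\,dz .
\]
Hence $\DF_\T(\varphi_t)={\bf M}_\ell(\varphi_t)=F(t)$. This proves the ``only if'' part of (ii).

The norm $\|\varphi_t\|=\inf_a\int|f_t-a|\,p\,dz$ extends to a positive continuous function of $t\in(-1,1)$. So a zero of $F$ in $(-1,1)$ rules out any inequality ${\bf M}_\ell\ge\epsilon\|\cdot\|$. By Calabi's theorem \cite{Cal}, an extremal metric may be taken $\T$-invariant. Thus Theorem~\ref{thm:BJ} and Proposition~\ref{exist} prove (i).

Suppose now that the finite set $\Sigma$ of zeros of $F$ in $(-1,1)$ contains no rational number. Let $\varphi$ be any $\T$-equivariant test configuration of $X$, and put $g=g_\varphi$. Fix $K_0\ge0$ in $C_c^\infty(-1,1)$, positive on $\Sigma$. Let $K\in C_c^\infty((-1,1)\setminus\Sigma)$. For small $\delta>0$ and small $\delta'\in\R$, Proposition~\ref{exist} applies to
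\[
v=\ell+(\delta K_0+\delta'K)''/p ,
\]
because $F_v=F+\delta K_0+\delta'K$. We obtain
\begin{equation}\label{perturb}
{\bf M}_\ell(\varphi)+\int g\,(\delta K_0+\delta'K)''\,dz={\bf M}_v(\varphi)\ge\epsilon_v\|\varphi\|,\qquad\epsilon_v>0 .
\end{equation}
Taking $\delta'=0$ and $\delta\to0$ gives $\DF_\T\ge{\bf M}_\ell(\varphi)\ge0$.

Assume $\DF_\T=0$. Then the central fibre is reduced and ${\bf M}_\ell(\varphi)=0$. Letting $\delta\to0$ in \eqref{perturb}, with $\delta'$ of either sign, gives $\int gK''\,dz=0$. So $g$ is affine on each component of $(-1,1)\setminus\Sigma$.

The central fibre degenerates equivariantly, in a projective embedding, to a cycle of coordinate subspaces. Hence $\DHm_\varphi$ is a finite combination of images of uniform measures on simplices, under affine maps which send the vertices to rational points. It follows that $gp$ is piecewise polynomial with \emph{rational} break points. In particular $g$ is analytic near $\Sigma$, so it is affine on the whole interval.

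Now \eqref{perturb} gives $\|\varphi\|=0$. As the central fibre is reduced, the filtration has the single jump $\xi j+ck$ on the weight $j$ part of $H^0(X,-kK_X)$, for some constants $\xi,c$ and all sufficiently divisible $k$. The jumps are integers, so $\xi\in\Z$ and the test configuration is a product.
\end{proof}

\subsection{Asymptotics of the polynomial $F$}
The formulas \eqref{ell} and \eqref{F} define $\ell$ and $F=F_\ell$ for any smooth positive probability density $p$ on $[-1,1]$. If $\psi$ is smooth, with $\psi''<0$ and with a critical point $b\in(-1,1)$, we put
\[
N_\psi(z):=-z\psi'(z)+b\,\psi''(b)(z-b).
\]
This is the difference between $-z\psi'$ and its tangent line at $b$.

\begin{lemma}\label{asymptotic}
Let $p$ be proportional to $e^{M\psi+u}$. Here $\psi$ is as above and ranges over a compact subset of $C^\infty[-1,1]$, and $u$ ranges over a bounded subset. As $M\to\infty$, the following hold uniformly.
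\begin{enumerate}
\item[(a)] $F''/(Mp)\to N_\psi$ in $C^\infty[-1,1]$.
\item[(b)] Away from $b$ and $\pm1$, we have $MF/p\to N_\psi/\psi'^2$ in $C^2$ and $F'/p\to N_\psi/\psi'$ in $C^0$.
\item[(c)] $\max|F'|/p\le1+\max|\psi''|/\min|\psi''|+o(1)$, and $\max|F|/p\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Laplace's method, $\bar z\to b$ and $M\Var\to-1/\psi''(b)$. So $\ell/M\to b\psi''(b)(z-b)$. By \eqref{F-ode}, $F''/p=\ell-2-zp'/p$, which gives (a).

For $t>b$, Taylor's formula at $1$ reads
\[
F(t)=(1-t)p(1)+\int_t^1(z-t)F''(z)\,dz .
\]
Substituting $z=t+s/M$, we get
\[
\frac{MF(t)}{p(t)}=\frac{M(1-t)p(1)}{p(t)}+\int_0^{M(1-t)}s\,\frac{F''}{Mp}\Big(t+\frac sM\Big)\,\frac{p(t+s/M)}{p(t)}\,ds .
\]
The first term and its derivatives are exponentially small. The integrand tends to $sN_\psi(t)e^{s\psi'(t)}$, together with its $t$-derivatives. They are all dominated by a polynomial in $s$ times $e^{-cs}$, with $c>0$. This gives the limit of $MF/p$. The limit of $F'/p$ follows in the same way from $F'(t)=-p(1)-\int_t^1F''$. For $t<b$ we argue from the endpoint $-1$. This proves (b).

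We have $(\log p)''\le-k_M$, where $k_M=M\min|\psi''|-O(1)$. The function
\[
p(t)/k_M-\int_t^1(z-\bar z)p\,dz
\]
is positive at $\pm1$, and its derivative is $p$ times a nonincreasing function. So it is positive on $[-1,1]$. The integral in it is nonnegative, so \eqref{ell} and \eqref{F-ode} give $|F'|/p\le1+1/(k_M\Var)$. This is the first claim of (c). Integrating $F'$ from $t$ to the endpoint towards which $p$ decreases gives
\[
|F(t)|\le Cp(t)\int_0^\infty e^{-k_Ms^2/2}\,ds ,
\]
which is the second claim.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
By Theorem~\ref{criterion}, it suffices to find $W$ such that $\ell$ is tame, $\ell<n+1$, and $F_\ell$ has exactly two zeros in $(-1,1)$, both irrational.

\smallskip\noindent\emph{Step 1: a model.}
Put
\[
N_*(z)=(z-t_0)^2\big((z-t_0)^2-\eta^2\big)^2,\qquad q_*(z)=\frac{N_*(z)-N_*(0)}z .
\]
For $t_0=-1$ and $\eta=0$ we have $q_*=\sum_{k=0}^5(1+z)^k$, so $q_*'>0$ and $q_*''>0$ on $[-1,1]$. We fix nearby values for which these inequalities persist, and such that the points $t_\pm=t_0\pm\eta$ satisfy $-1<t_-<t_0<t_+<0$.

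Let $\psi_*$ be a primitive of $q_*(t_0)-q_*$. Then $\psi_*''<0$, $\psi_*'''<0$, and the critical point of $\psi_*$ is $t_0$. Moreover $N_{\psi_*}=N_*$, since the two functions differ by an affine function and both have a double zero at $t_0$.

Choose disjoint closed intervals $I_-,I_0,I_+\subset(-1,0)$ around $t_-,t_0,t_+$, a constant $C_1$, and a neighbourhood $\mathcal U$ of $\psi_*$ in $C^\infty[-1,1]$, such that every $\psi\in\mathcal U$ has the following properties:
\begin{itemize}
\item $\psi''<0$, its critical point is interior to $I_0$, and $2+\max|\psi''|/\min|\psi''|<C_1$;
\item $N_\psi''>0$ on $I_0$, and $(N_\psi/\psi'^2)''>0$ on $I_\pm$;
\item $N_\psi>0$ outside the interiors of the three intervals.
\end{itemize}
We fix the stiffness $\lambda=100\,C_1+1000$.

\smallskip\noindent\emph{Step 2: a two-parameter family.}
For $\psi\in\mathcal U$ put
\[
\Phi(\psi)=\Big(\min_{I_-}N_\psi/\psi'^2,\ \min_{I_+}N_\psi/\psi'^2\Big)\in\R^2 .
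\]
Then $\Phi(\psi_*)=0$. Up to the factors $\psi_*'(t_\pm)^{-2}$, the derivative of $\Phi$ at $\psi_*$ in a direction $h$ has components $-t_\pm h'(t_\pm)$ plus linear expressions in $h'(t_0)$ and $h''(t_0)$.

For $h=\log(x+z)$, this derivative is a rational function $e(x)$ with values in $\R^2$. Each of its two components has a pole, at $x=-t_\pm$, which the other does not have. So no nontrivial linear combination of the components is constant. A rational function taking equal values at $x$ and $x+1$ for infinitely many $x$ is constant. Hence the vectors $e(x+1)-e(x)$, for $x=4,6,8,\dots$, span $\R^2$.

Choose two such integers $x_1,x_2$ giving a basis, and put
\[
h_i=\log\frac{x_i+1+z}{x_i+z},\qquad h_0=\sum_{i=1,2}\log\big((x_i+z)(x_i+1+z)\big).
\]
For small $\delta>0$, the functions $\psi_*+s_1h_1+s_2h_2$, with $s\in[-\delta,\delta]^2$, lie in $\mathcal U$, and $\Phi$ has winding number $\pm1$ about $0$ on the boundary of this square. We also take $\delta$ so small that $\psi_*-2\delta h_0$ has negative second and third derivatives.

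Approximate $\psi_*-2\delta h_0$ by a sum $\sum_k\alpha_k\log p_k$ as in Lemma~\ref{dense}. Adding a term with a tiny coefficient, we may assume that a block of type I with $\gamma=-H$ occurs. If the approximation is close enough, the family
\[
\psi_s=\sum_k\alpha_k\log p_k+2\delta h_0+s_1h_1+s_2h_2,\qquad s\in[-\delta,\delta]^2,
\]
lies in $\mathcal U$ and has the same winding number. The blocks of type II, and hence the constant $C_W$, are now fixed.

\smallskip\noindent\emph{Step 3: a solution with real coefficients.}
Let $d$ be given by Lemma~\ref{realize} for $\lambda$ and $x_*=\max(x_1,x_2)$. Fix a monic polynomial $R_0$ of degree $10$ with distinct roots in $(-3,-2)$. For large $M$, put $n_0=\lfloor2M\delta\rfloor$ and $n_i=\lfloor Ms_i\rfloor$, and define
\begin{align*}
P_{M,s}&=(2+z)^{12(d-1)}\prod_kp_k^{\lfloor M\alpha_k\rfloor}\prod_{i=1,2}(x_i+z)^{n_0-n_i-1}(x_i+1+z)^{n_0+n_i},\\
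R_{M,s}&=R_0\prod_{i=1,2}(x_i+Ms_i-n_i+z).
\end{align*}
We normalize the $p_k$ to have rational coefficients, so that $P_{M,s}\in\Q[z]$. The polynomial $R_{M,s}$ has $12$ distinct roots in $(-2-x_*,-2)$.

Although neither factor is continuous in $s$, the product $P_{M,s}R_{M,s}$ is. Let $p$ be the probability density proportional to it. Then $\log p-M\psi_s$ is bounded in $C^\infty$, up to constants, so Lemma~\ref{asymptotic} applies. By (b), the continuous map
\[
s\mapsto\Big(\min_{I_-}MF/p,\ \min_{I_+}MF/p\Big)
\]
converges uniformly to $s\mapsto\Phi(\psi_s)$. For large $M$ it has nonzero winding number on the boundary, and so it vanishes at some $s$.

We claim that, for large $M$ and this $s$, the function $F$ is positive on $(-1,1)$ except for one double zero $\tau_\pm$ in the interior of each $I_\pm$.
\begin{itemize}
\item On $I_\pm$, by (b), $(F/p)''>0$ and $F/p$ is positive at the endpoints. Its minimum is $0$.
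\item Between the three intervals, $F>0$ by (b).
\item To the left of $I_-$ and to the right of $I_+$, $F''>0$ by (a). The boundary conditions \eqref{F-ode} then give $F>0$.
\item On $I_0$ we count signs, as in \cite{Hw}. By (a), $F''/p$ is convex, so $\{F''<0\}$ is an interval. By (b), $F'$ is positive at the left endpoint and negative at the right one. So $F'$ changes sign only once, and $F$ is bounded below by its positive values at the endpoints.
\end{itemize}
Moreover, by (c), $F<p/C_W$ and $|F'|<C_1p$.

We fix such $M$ and $s$, with $M$ so large that the four powers of $x_i+z$ and $x_i+1+z$ in $P_{M,s}$ are volume polynomials of blocks of type I. Write $P=P_{M,s}$.

\smallskip\noindent\emph{Step 4: a solution with rational coefficients.}
Given an affine function $\tilde\ell$ and two points $\tilde\tau_\pm$, consider the linear map from polynomials $R$ of degree $\le12$ to $\R^6$ with components
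\begin{equation}\label{six}
\int(\tilde\ell-1)PR\,dz,\qquad\int z\tilde\ell\,PR\,dz,\qquad\tilde F(\tilde\tau_\pm),\qquad\tilde F'(\tilde\tau_\pm),
\end{equation}
where $\tilde F(t)=\int_t^1(t+\tilde\ell(z)(z-t))PR\,dz$. For the data $(\ell,\tau_\pm)$ of Step 3, the kernel of this map contains $R_{M,s}$. We claim that the map is surjective for these data.

Suppose that a linear combination of the six functionals vanishes. It is the integral of $PR$ against the measure
\[
\phi\,dz-\sum_\pm c'_\pm\tau_\pm\delta_{\tau_\pm},
\]
where, for constants $a,a',c_\pm,c'_\pm$,
\[
\phi=a(\ell-1)+a'z\ell+\sum_\pm\Big(c_\pm\big(\tau_\pm+\ell\cdot(z-\tau_\pm)\big)+c_\pm'(1-\ell)\Big)\mathbf 1_{z>\tau_\pm}.
\]
The function $\phi$ is a polynomial of degree $\le2$ on each of three intervals, so it has at most $8$ sign changes. Take $R=(z-\tau_-)^2(z-\tau_+)^2R_1$, where $R_1\ne0$ has degree $\le8$ and $R_1\phi\ge0$. This shows that $\phi=0$. The point masses must then vanish too, so $c_\pm'=0$ because $\tau_\pm\ne0$.

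The function $\ell$ is not constant, for otherwise $F(t)=\int_t^1zp\,dz$ would be positive on $(-1,1)$. The identity $\phi=0$ on the three successive intervals therefore gives $a=a'=0$, then $c_-=0$, then $c_+=0$. This proves the claim.

It follows that the kernel of \eqref{six} varies continuously for $(\tilde\ell,\tilde\tau_\pm)$ near $(\ell,\tau_\pm)$. We choose $\tilde\ell$ with rational coefficients, and
\[
\tilde\tau_\pm=t'\pm\eta'\sqrt2,\qquad t',\eta'\in\Q,\quad\eta'>0 .
\]
Such data are dense. The last four conditions defining the kernel say that $((t-t')^2-2\eta'^2)^2$ divides the polynomial $\tilde F$, so the kernel is defined over $\Q$. We can thus find $\tilde\ell$, $\tilde\tau_\pm$ and a \emph{rational} polynomial $R$ in the kernel, arbitrarily close to $\ell$, $\tau_\pm$ and $R_{M,s}$.

Let $\tilde p$ be the probability density proportional to $PR$. By the first two conditions, $\tilde\ell$ is its balanced affine function, and after normalization $\tilde F$ is the associated polynomial \eqref{F}. If the perturbation is small, then:
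\begin{itemize}
\item $R$ has $12$ distinct roots in $(-2-x_*,-2)$;
\item $\tilde F<\tilde p/C_W$ and $|\tilde F'|<C_1\tilde p$;
\item $\tilde F/\tilde p$ is strictly convex on $I_\pm$, with a double zero at $\tilde\tau_\pm\in I_\pm$;
\item $\tilde F>0$ on the rest of $(-1,1)$, by $C^1$-closeness and \eqref{F-ode}.
\end{itemize}

Lemma~\ref{realize} provides a block $W_0$ of type III, of stiffness $\lambda$, with volume polynomial $(2+z)^{12(d-1)}R$. We may take its dimension as large as we like, in particular larger than $\max\tilde\ell$. Let $W$ be the product of $W_0$ with the blocks of types I and II corresponding to the other factors of $P$.

The Fano manifold $X$ of \S\ref{s:X} then has Duistermaat--Heckman density $\tilde p$. Its balanced affine function $\tilde\ell$ is tame and smaller than $n+1$. The only zeros of $F_{\tilde\ell}$ in $(-1,1)$ are the irrational numbers $t'\pm\eta'\sqrt2$. By Theorem~\ref{criterion}, $(X,K_X^{-1})$ is relatively K-polystable and $2\pi c_1(X)$ contains no extremal metric. \qed

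\begin{rem}
Applying Proposition~\ref{exist} to $v=\ell+\delta K_0''/p$, as in the proof of Theorem~\ref{criterion}, shows that these manifolds carry K\"ahler metrics $\omega\in2\pi c_1(X)$ with $\Scal(\omega)-\ell_{\ext}(\mu_\omega)$ arbitrarily small in the uniform norm.
\end{rem}

\end{document}
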